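\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1.\/ }}

\begin{document}

\title[Ordinary primes in weight four]{A positive proportion of the
primes are ordinary for a non-CM newform of weight four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a(n)$ be the $n$-th Fourier coefficient of $\eta(2z)^4\eta(4z)^4$,
the newform of weight $4$ and level $8$. We prove that the primes $p$
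which do not divide $a(p)$ have lower density at least $(3\log2-2)/9$.
This appears to be the first newform of weight at least $4$ without
complex multiplication for which infinitely many ordinary primes are
known. The proof identifies the prime factors of a determinant of Hankel
type built from the recurrence of Wilson polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sum_{n\ge1}c(n)q^n$, $q=e^{2\pi iz}$, be a normalized newform of
weight $k\ge2$. Call a prime $p$ {\em ordinary\/} for this form if $p$
does not divide $c(p)$. Ordinarity is the standard hypothesis in Hida
theory and in much of Iwasawa theory. For a form without complex
multiplication (CM), one expects that almost all primes are ordinary.

In small weight, ordinary primes come from Chebotarev's theorem. If
$k\le3$, then the bound $|c(p)|\le2p^{(k-1)/2}$ leaves only finitely many
possibilities for $c(p)/p$ at non-ordinary primes, and these can be
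avoided by congruence conditions (see \cite{Serre,Ogus} for arguments of
this kind). For $k\ge4$ the number of possibilities grows with $p$, and
the argument breaks down. It is a long-standing problem to show that a
non-CM newform of weight $k\ge4$ has {\em infinitely many\/} ordinary
primes. As far as we know, this has not been done for any such form. We
refer to \cite{Gouvea} for a discussion and for numerical data.

In this paper we solve the problem for
\begin{equation}\label{eq:f}
\begin{split}
f(z)=\eta(2z)^4\eta(4z)^4&=\sum_{n\ge1}a(n)q^n\\
&=q-4q^3-2q^5+24q^7-11q^9-44q^{11}+\cdots,
\end{split}
\end{equation}
the newform of weight $4$ on $\Gamma_0(8)$. It does not have CM, and its
smallest odd non-ordinary prime is $11$.

\begin{thm}\label{thm:main}
With $a(n)$ defined by \eqref{eq:f}, we have
\begin{equation}\label{eq:main}
\liminf_{X\to\infty}
\frac{\#\{p\le X:\ p\text{ prime},\ p\nmid a(p)\}}
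{\#\{p\le X:\ p\text{ prime}\}}
\ge\frac{3\log2-2}{9}=0.0088\ldots.
\end{equation}
In particular, $f$ has infinitely many ordinary primes.
\end{thm}

The same bound then holds for all twists of $f$ by Dirichlet characters.
By a congruence of Beukers \cite{Beukers}, the theorem can also be stated
in terms of the Ap\'ery numbers
$A(n)=\sum_{k=0}^n\binom nk^2\binom{n+k}k^2$.

\begin{cor}\label{cor:Apery}
The odd primes $p$ which do not divide $A\big(\frac{p-1}2\big)$ have
lower density at least $(3\log2-2)/9$.
\end{cor}

Our treatment of determinants resembles that of Fulmek and Krattenthaler \cite{FK}.
Building on \cite{HG}, they count rhombus tilings by means of a Hankel
determinant which is a sum of products of two Vandermonde determinants.
They find its linear factors by exhibiting dependencies among the columns
at special values of a parameter, and they compute what is left with the
help of orthogonal polynomials. We work with a sum of the
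same shape, with primes in the role of the linear factors. Each
non-ordinary prime forces additional dependencies modulo that prime, and
a Hankel determinant evaluation shows that there is not enough room for
all the resulting factors.

The closest earlier results are very recent. The idea of refuting a
congruence that is supposed to hold at all large primes by the size of a
determinant is due to Matsusaka \cite{Matsusaka}, who applied it to finite
zeta values. Bachmann \cite{Bachmann} adapted it to prove that there are
infinitely many non-Wieferich and non-Wolstenholme primes. Positive
proportions of non-Wieferich and of non-Wall--Sun--Sun primes are obtained
in \cite{Ogarko} and \cite{WSS}. Estimating a Hankel determinant one
prime at a time is also the heart of Fauzan's proof \cite{Fauzan} that
$\zeta(5)$ is irrational, and our non-vanishing argument is of the same
kind as the one in \cite[Sec.~5]{FLSZ}.

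Bernoulli numbers, Fermat quotients and Fibonacci quotients are congruent
to harmonic sums, which satisfy recurrences of first order. We work
instead with an irreducible recurrence of second order, and we use three
of its properties. First, it has a polynomial solution modulo $p^3$.
Second, the values of this solution at the {\em three\/} points $-\frac14$,
$-\frac12$, $-\frac34$ are all congruent to $\pm a(p)$. Third, its
solutions on $\pm\frac14+\Z$ are $2$-adically analytic. The idea of
evaluating an Ap\'ery-like sequence at $-\frac12$ goes back to
\cite{Beukers}; see \cite{Zagier} for its archimedean counterpart.

The paper is organized as follows. In Section~\ref{sec:outline} we deduce
Theorem~\ref{thm:main} and Corollary~\ref{cor:Apery} from estimates for a
determinant $D_N$. This determinant is constructed in
Section~\ref{sec:construct}. Its prime factors are found in
Section~\ref{sec:estimates}, and its size is bounded in
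Section~\ref{sec:Hankel}. Section~\ref{sec:aux} contains four auxiliary
lemmas, and Section~\ref{sec:open} lists some open problems.

Throughout, $p$ denotes a prime, $v_p$ is the $p$-adic valuation, and
$\Z_{(p)}$ is the ring of rational numbers $y$ with $v_p(y)\ge0$. We write
$(y)_k=y(y+1)\cdots(y+k-1)$, $y_+=\max(y,0)$, and
$H(k)=\prod_{i=0}^{k-1}i!$. All implied constants are absolute.


\section{Outline of proofs}\label{sec:outline}

Let $\vartheta_f(X)$ be the sum of $\log p$ over the primes $p\le X$ with
$p\nmid a(p)$. For a positive integer $N$ put
\begin{equation}\label{eq:Phi}
\Phi_N(p)=\#\big\{0\le j<2N:\floor{j/p}\text{ is odd}\big\}
+(2N-8p)_+-\sum_{j=1}^3(N-jp)_+.
\end{equation}

\medskip
{\sc Proof of Theorem~\ref{thm:main}}.
For each $N\ge18$, Proposition~\ref{prop:nonzero} and \eqref{eq:D} provide
a {\em nonzero\/} rational number $D_N$. Thus
$\log|D_N|=\sum_pv_p(D_N)\log p$. The valuations are bounded from below in
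Lemma~\ref{lem:val}. Since $\sum_{p\le2N}(\log p)/p=O(\log N)$, that lemma
gives
$$
\log|D_N|\ge\sum_{\sqrt{2N}<p\le2N}\Phi_N(p)\log p
-\frac{3N}2\,\vartheta_f(2N)-O(N^{3/2}\log N).
$$
By Lemma~\ref{lem:primes}, the sum on the right-hand side equals
$\big(2\log2-\frac23+o(1)\big)N^2$. On the other hand,
Lemma~\ref{lem:size} says that
$$
\log|D_N|\le N^2\log2+O(N\log N).
$$
Comparing the two bounds, we obtain
$$
\frac{3N}2\,\vartheta_f(2N)\ge\Big(\log2-\frac23-o(1)\Big)N^2.
$$
Hence $\vartheta_f(X)\ge\big(\frac19(3\log2-2)-o(1)\big)X$ as
$X\to\infty$. The numerator in \eqref{eq:main} is at least
$\vartheta_f(X)/\log X$, so the prime number theorem completes the proof.
\qed

\bigskip
{\sc Proof of Corollary~\ref{cor:Apery}}.
Let $p>5$ and $m=(p-1)/2$. We have $-m\equiv m+1\equiv\frac12\pmod p$.
Therefore, by \eqref{eq:Uap} below,
$$
A(m)=\sum_{k=0}^m\frac{(-m)_k^2\,(m+1)_k^2}{k!^4}
\equiv\sum_{k=0}^m\frac{(\frac12)_k^4}{k!^4}\equiv a(p)\pmod p.
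$$
This is Beukers' congruence. Now apply Theorem~\ref{thm:main}.
\qed


\section{From Fourier coefficients to determinants}\label{sec:construct}

The only information about $f$ that we need is the following pair of
congruences. The first is due to Kilbourn \cite{Kilbourn}, and both are
contained in \cite[Theorem~1]{LTYZ}. We shall use them only modulo $p$.

\begin{thm}\label{thm:super}
For every prime $p>5$,
\begin{align}
\sum_{k=0}^{p-1}\frac{(\frac12)_k^4}{k!^4}&\equiv a(p)\pmod{p^3},
\label{eq:super1}\\
\sum_{k=0}^{p-1}\frac{(\frac14)_k\,(\frac34)_k\,(\frac12)_k^2}{k!^4}
&\equiv(-1)^{(p-1)/2}a(p)\pmod{p^3}.\label{eq:super2}
\end{align}
\end{thm}

In \cite{LTYZ} the right-hand side of \eqref{eq:super2} appears as the
$p$-th coefficient of the newform
$\eta(4z)^{16}/\big(\eta(2z)^4\eta(8z)^4\big)$ of level $16$. This form
equals $-if(z+\frac14)$, which explains the sign.

Both sums belong to one family. Define the polynomials
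\begin{equation}\label{eq:T}
T_k(x)=\frac{(-x)_k\,(x+1)_k\,(\frac12)_k^2}{k!^4}
=\frac{(-1)^k}{16^k}\binom{2k}k^2\binom xk\binom{x+k}k
\end{equation}
and $U_m(x)=\sum_{k=0}^mT_k(x)$. They are invariant under $x\mapsto-1-x$,
and $U_m(0)=U_m(-1)=1$. Since $p$ divides $(\frac12)_k$ for $k>(p-1)/2$,
Theorem~\ref{thm:super} implies that, for $p>5$,
\begin{equation}\label{eq:Uap}
U_{(p-1)/2}(x_0)\equiv\pm a(p)\pmod p
\quad\text{for }x_0\in\big\{-\tfrac14,-\tfrac12,-\tfrac34\big\},
\end{equation}
with the plus sign if $x_0=-\frac12$.

Next, put $b(x)=(x+\frac12)(2x^2+2x+1)$, and let $\cL$ be the operator
\begin{align}
\cL F(x)&=(x+1)^3F(x+1)-b(x)F(x)+x^3F(x-1)\label{eq:L1}\\
&=(x+1)^3\Delta F(x)-x^3\Delta F(x-1)+(x+\tfrac12)F(x),\label{eq:L2}
\end{align}
where $\Delta F(x)=F(x+1)-F(x)$.

\begin{lem}\label{lem:telescope}
For $m\ge0$ we have $\cL U_m(x)=\frac12(2m+1)^2(2x+1)\,T_m(x)$.
\end{lem}

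\begin{proof}
Let $\phi_k(x)=(-x)_k(x+1)_k=(-1)^k(x-k+1)_{2k}$. For $k\ge1$ we have
\begin{gather*}
\Delta\phi_k(x)=-2k(x+k)\phi_{k-1}(x),\qquad
\Delta\phi_k(x-1)=-2k(x-k+1)\phi_{k-1}(x),\\
(x+1)^3(x+k)-x^3(x-k+1)=(2x+1)\big((k+1)x(x+1)+k\big),\\
x(x+1)\phi_{k-1}(x)=k(k-1)\phi_{k-1}(x)-\phi_k(x).
\end{gather*}
Inserting these identities in \eqref{eq:L2} gives
$$
\cL\phi_k(x)=2(2x+1)\big((k+\tfrac12)^2\phi_k(x)-k^4\phi_{k-1}(x)\big).
$$
This also holds for $k=0$, with the last term omitted. After
multiplication by $(\frac12)_k^2/k!^4$, the sum over $k=0,\dots,m$
telescopes.
\end{proof}

We now define a function $W:\frac14\Z\to\Q$ with $\cL W=0$, one coset of
$\Z$ at a time.
\begin{itemize}
\item For $x\in\Z$, let $W(x)=\sum_{k\ge0}T_k(x)$. The terms with $k>|x|$
vanish, so Lemma~\ref{lem:telescope} with large $m$ gives $\cL W(x)=0$.
\item For $x_0\in\{-\frac14,-\frac12,-\frac34\}$, let $W$ on $x_0+\Z$ be
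the solution of $\cL W=0$ with $W(x_0)=0$ and $W(x_0+1)=1$.
\end{itemize}
For $n\ge0$, the number $W(n)$ is, up to normalization, the value at $0$
of the $n$-th Wilson polynomial with all four parameters equal to
$\frac12$ (cf.\ \cite[Sec.~1.1]{KS}). The integers
$16^nW(n)=1,8,88,1088,\dots$ form a well-known Ap\'ery-like sequence.

The substitution $x\mapsto-1-x$ maps solutions of $\cL F=0$ to solutions,
and it permutes the three points $x_0$. Comparing initial values, we find
\begin{equation}\label{eq:sym}
W(-1-x)=\kappa\,W(x),\qquad\kappa\in\{1,27,\tfrac1{27}\},
\end{equation}
where $\kappa$ depends only on the coset of $x$. We also note that
\begin{equation}\label{eq:notboth}
\big(W(x),W(x+1)\big)\ne(0,0)\quad\text{for all }x\in\tfrac14\Z.
\end{equation}
Indeed, otherwise the recurrence would lead back to $W(x_0+1)=0$, to
$W(0)=0$, or to $W(-1)=0$.

Let $p>5$ and $x\in\frac14\Z\setminus\Z$. Denote by $x^+$ the smallest
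positive element of $x+\Z$ with $p\mid4x^+$. As $x$ runs through the three
non-integral cosets, $x^+$ runs through $p/4$, $2p/4$, $3p/4$. We call $x$
{\em inner\/} (with respect to $p$) if $x^+-p\le x<x^+$, and {\em outer\/}
otherwise. Integers are neither inner nor outer. Each residue class
modulo $p$ contains exactly three inner points, one from each coset.

The next proposition is the place where $a(p)$ enters.

\begin{prop}\label{prop:local}
Let $p>5$ and $U=U_{(p-1)/2}$. Put $\ep_p=1$ if $p\mid a(p)$, and $\ep_p=0$
otherwise. For $x\in\frac14\Z$ let
\begin{equation}\label{eq:C}
C(x)=(x+1)^3\big(U(x)W(x+1)-U(x+1)W(x)\big).
\end{equation}
Then the following statements hold.
\begin{enumerate}
\item[(a)] At least one of $U(x)$ and $U(x+1)$ is a unit of $\Z_{(p)}$.
\item[(b)] If $x\in\Z$, then $v_p(W(x))\ge0$ and $v_p(C(x))\ge3$.
\item[(c)] If $x\notin\Z$ and $|4x|<p^2$, then $v_p(W(x))\ge\ep_p-3$ and
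$v_p(C(x))\ge\ep_p$.
\item[(d)] If $x$ is inner, then $v_p(W(x))\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m=(p-1)/2$. The coefficients of $U$ lie in $\Z_{(p)}$. For
$x\in\Z_{(p)}$, the numbers $x-m+1,\dots,x+m$ and $x+\frac12$ represent all
residue classes modulo $p$. Hence $p$ divides $(2x+1)T_m(x)$, and
Lemma~\ref{lem:telescope} gives
\begin{equation}\label{eq:LU}
v_p(\cL U(x))\ge3\qquad(x\in\Z_{(p)}).
\end{equation}
Moreover, by \eqref{eq:L1} and $\cL W=0$,
\begin{equation}\label{eq:Green}
C(x)-C(x-1)=U(x)\,\cL W(x)-W(x)\,\cL U(x)=-W(x)\,\cL U(x).
\end{equation}

(a) We may replace $x$ by its residue $j\in\{0,\dots,p-1\}$. The cases
$j=0$ and $j=p-1$ follow from $U(0)=1$. If $1\le j\le p-2$ and
$U(j)\equiv U(j+1)\equiv0\pmod p$, then \eqref{eq:LU} gives
$U(j-1)\equiv0\pmod p$. Continuing downwards, we reach the contradiction
$U(0)\equiv0\pmod p$.

(b) The first claim is visible in \eqref{eq:T}. The second follows from
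$C(-1)=0$, \eqref{eq:LU} and \eqref{eq:Green}.

(c) We use induction, starting from the point $x_0$ in the coset of $x$.
The values $W(x_0)$ and $W(x_0+1)$ are integers, and
$C(x_0)=(x_0+1)^3U(x_0)$ has valuation at least $\ep_p$ by \eqref{eq:Uap}.

Suppose that the bounds hold for $W(x-1)$, $W(x)$ and $C(x-1)$. By
\eqref{eq:LU} and \eqref{eq:Green}, the bound for $C(x)$ follows. Now let
$|4(x+1)|<p^2$. If $x+1$ is a unit, the recurrence gives the bound for
$W(x+1)$. If not, then $v_p(x+1)=1$ and $U(x)\equiv U(-1)=1\pmod p$, and
the bound follows from
$$
U(x)W(x+1)=U(x+1)W(x)+\frac{C(x)}{(x+1)^3}.
$$

In the other direction, suppose that the bounds hold for $W(x)$, $W(x+1)$
and $C(x)$, where $|4x|<p^2$. Again \eqref{eq:Green} takes care of
$C(x-1)$. If $x$ is a unit, the recurrence takes care of $W(x-1)$. If not,
then $v_p(x)=1$ and $U(x)\equiv1\pmod p$, and we use
$U(x)W(x-1)=U(x-1)W(x)-C(x-1)/x^3$.

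(d) When we compute $W(x)$ from $W(x_0)$ and $W(x_0+1)$ by the recurrence,
we divide only by cubes of elements of $x+\Z$ which lie strictly between
$x^+-p$ and $x^+$. These are units.
\end{proof}

We are ready to construct the determinant. For $N\ge18$ let
$$
S_N=\{x\in\tfrac14\Z:\ -N\le4x<N\}.
$$
The numbers $4x$ with $x\in S_N$ are $2N$ consecutive integers.

\begin{prop}\label{prop:nonzero}
There are integers $k_0,k_1\ge N-3$ with $k_0+k_1=2N$ such that the square
matrix $M_N$ with rows indexed by $x\in S_N$ and with columns
\begin{equation}\label{eq:columns}
(4x)^iW(x)\quad(0\le i<k_0),\qquad(4x)^iW(x+1)\quad(0\le i<k_1)
\end{equation}
is nonsingular.
\end{prop}

\begin{proof}
Consider all columns $(4x)^iW(x+c)$ with $i\ge0$ and $c\in\{0,1\}$, ordered
lexicographically by $(i,c)$. By \eqref{eq:notboth} and Lagrange
interpolation, they span $\Q^{2N}$. Keep those columns which are not linear
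combinations of earlier ones. If the column $(i,c)$ is such a combination,
then so is the column $(i+1,c)$, as we see on multiplying by $4x$. Hence
the columns that we keep have the form \eqref{eq:columns}, and they form a
basis. It remains to show that the columns with $i<N-3$ are linearly
independent.

Suppose that $P,Q\in\Q[x]$ have degrees at most $N-4$ and satisfy
\begin{equation}\label{eq:dep}
P(x)W(x)+Q(x)W(x+1)=0\qquad(x\in S_N).
\end{equation}
There are $2N-4$ points $x$ for which both $x$ and $x+1$ lie in $S_N$. For
such $x$, multiply \eqref{eq:dep} at $x+1$ by $(x+2)^3$, and eliminate
$W(x+2)$ by the recurrence. This gives a second linear equation for $W(x)$
and $W(x+1)$. By \eqref{eq:notboth}, the determinant of the two equations,
$$
P(x)\big((x+2)^3P(x+1)+b(x+1)Q(x+1)\big)+(x+1)^3Q(x)Q(x+1),
$$
vanishes at these points. It is a polynomial of degree at most $2N-5$, so
it vanishes identically. If $Q\ne0$, then $\rho=-P/Q$ solves
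\eqref{eq:Riccati}, contrary to Lemma~\ref{lem:Riccati}. Thus $Q=0$, and
then $P=0$ as well.
\end{proof}

Fix such $k_0$ and $k_1$, so that $|k_0-N|=|k_1-N|\le3$, and put
\begin{equation}\label{eq:D}
D_N=\frac{\det M_N}{H(k_0)H(k_1)}.
\end{equation}
Equivalently, $D_N$ is the determinant obtained from $M_N$ by replacing
$(4x)^i$ by $\binom{4x}i$.


\section{Determinant estimates}\label{sec:estimates}

\begin{lem}\label{lem:val}
Let $N\ge18$.
\begin{enumerate}
\item[(i)] If $\sqrt{2N}<p\le2N$, then
$$
v_p(D_N)\ge\Phi_N(p)-\frac{3N}2(1-\ep_p)-O(N/p).
$$
\item[(ii)] If $p>2N$, then $v_p(D_N)\ge0$.
\item[(iii)] If $p\le\sqrt{2N}$, then $v_p(D_N)\log p\ge-O(N\log N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The proof has five steps. In Step~1 we explain how Vandermonde factors are
extracted from a block of rows. In Step~2 we apply this to a single
residue class modulo a large prime, and in Step~3 we add over the residue
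classes to obtain (i). Step~4 treats the remaining odd primes, and Step~5
treats the prime $2$.

\step{Step 1. Vandermonde factors}
For a finite set $I\subset\frac14\Z$ let
$$
V(I)=\prod_{x,y\in I,\ x<y}(4y-4x).
$$
Let $J\subset\frac14\Z$ have $\ell$ elements, let $\alpha_x,\beta_x\in\Q$,
and let $P_j,Q_j$, $1\le j\le\ell$, be polynomials with coefficients in
$\Z_{(p)}$. Then
\begin{multline}\label{eq:Vand}
\det_{x\in J,\ 1\le j\le\ell}\big(\alpha_xP_j(4x)+\beta_xQ_j(4x)\big)\\
=\sum_{I\subseteq J}c_I\,V(I)\,V(J\setminus I)
\prod_{x\in I}\beta_x\prod_{x\in J\setminus I}\alpha_x
\end{multline}
with $c_I\in\Z_{(p)}$. To see this, expand by linearity in the rows. The
coefficient of the product belonging to $I$ is a polynomial over
$\Z_{(p)}$ in the numbers $4x$. It is alternating in those from $I$, and
also in those from $J\setminus I$.

We shall split the rows of $M_N$ into blocks. By Laplace expansion,
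$v_p(\det M_N)$ is at least the sum, over the blocks, of the smallest
valuation of a maximal minor of the block. We shall also use the
inequality
\begin{equation}\label{eq:convex}
\binom r2+\binom s2=\frac{(r+s-1)^2+(r-s)^2-1}4
\ge\floor{\frac{(r+s-1)^2}4}
\end{equation}
for integers $r,s\ge0$.

\step{Step 2. One residue class modulo a large prime}
Let $\sqrt{2N}<p\le2N$. Then $p>5$, and both $|4x|$ and $|4(x+1)|$ are less
than $p^2$ for $x\in S_N$. Let $J$ be the set of the elements of $S_N$ in a
fixed residue class modulo $p$. Suppose that $J$ has $\ell$ elements, of
which $\ell_{\rm fr}$ are non-integral and $\ell_{\rm out}$ are outer. We
claim that, if the class is not that of $-1$, every maximal minor of the
block $J$ has valuation at least
\begin{equation}\label{eq:block}
\floor{\ell^2/4}+(\ell-8)_+-2\ell_{\rm out}-(1-\ep_p)\ell_{\rm fr}.
\end{equation}

Put
$$
\beta_x=U(x)W(x+1)-U(x+1)W(x)=\frac{C(x)}{(x+1)^3}.
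$$
By Proposition~\ref{prop:local}(a), one of $U(x)$ and $U(x+1)$ is a unit
for all $x\in J$. If it is $U(x)$, multiply row $x$ by $U(x)$, put
$\alpha_x=W(x)$, and substitute $U(x)W(x+1)=U(x+1)\alpha_x+\beta_x$.
Otherwise multiply row $x$ by $U(x+1)$, put $\alpha_x=W(x+1)$, and
substitute $U(x+1)W(x)=U(x)\alpha_x-\beta_x$. In both cases the minor takes
the form \eqref{eq:Vand}, and its valuation has not changed.

Since $x+1$ is a unit, $x+1$ is inner whenever $x$ is. Therefore
Proposition~\ref{prop:local} gives the following lower bounds.
$$
\begin{array}{l|ccc}
&x\text{ integral}&x\text{ inner}&x\text{ outer}\\ \hline
v_p(\alpha_x)&0&0&\ep_p-3\\
v_p(\beta_x)&3&\ep_p&\ep_p
\end{array}
$$

Let first $\ep_p=1$, and consider a term of \eqref{eq:Vand} with $|I|=k$.
The two Vandermonde factors contribute at least
$\binom k2+\binom{\ell-k}2$. In the table, the second row exceeds the
first by $3$, except at inner points, where it exceeds it by $1$. There
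are at most three inner points in $J$. So the term has valuation at least
$$
\binom k2+\binom{\ell-k}2+3k-2\min(k,3)-2\ell_{\rm out}.
$$
We bound this in two ways. Using $\min(k,3)\le k$ and \eqref{eq:convex},
we get
$$
\binom{k+1}2+\binom{\ell-k}2-2\ell_{\rm out}
\ge\floor{\ell^2/4}-2\ell_{\rm out}.
$$
Using $\min(k,3)\le3$ and \eqref{eq:convex}, we get
$$
\binom{k+3}2+\binom{\ell-k}2-9-2\ell_{\rm out}
\ge\floor{\ell^2/4}+\ell-8-2\ell_{\rm out}.
$$
This proves \eqref{eq:block} for $\ep_p=1$. For $\ep_p=0$, each entry of
the table belonging to a non-integral point drops by at most $1$. This
accounts for the last term in \eqref{eq:block}.

For the class of $-1$, apply \eqref{eq:Vand} with $\alpha_x=W(x)$ and
$\beta_x=W(x+1)$. These numbers have valuation at least $-3$, so every
maximal minor has valuation at least $\floor{(\ell-1)^2/4}-3\ell$. This
falls short of \eqref{eq:block} by at most $O(\ell)=O(N/p)$.

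\step{Step 3. Proof of {\rm(i)}}
We add \eqref{eq:block} over the $p$ residue classes. Their sizes $\ell$
are those of the residue classes in $\{0,1,\dots,2N-1\}$, and
$\floor{\ell^2/4}=\sum_{i=0}^{\ell-1}\lceil i/2\rceil$. Hence
$$
\sum\floor{\ell^2/4}=\sum_{j=0}^{2N-1}\Big\lceil\tfrac12\floor{j/p}\Big\rceil,
\qquad\sum(\ell-8)_+\ge(2N-8p)_+.
$$
In the coset with $4x^+=jp$, the outer points are those with $4x\ge jp$ or
$4x<-(4-j)p$. The number of them in $S_N$ is
$\frac14(N-jp)_++\frac14(N-(4-j)p)_++O(1)$. Summing over $j=1,2,3$, we find
$$
2\sum\ell_{\rm out}=\sum_{j=1}^3(N-jp)_++O(1),\qquad
\sum\ell_{\rm fr}=\frac{3N}2+O(1).
$$
Finally, since $p^2>2N$ and $|k_c-N|\le3$,
\begin{align*}
v_p\big(H(k_0)H(k_1)\big)&=2\sum_{i=0}^{N-1}\floor{i/p}+O(N/p)\\
&=\sum_{j=0}^{2N-1}\Big\lfloor\tfrac12\floor{j/p}\Big\rfloor+O(N/p).
\end{align*}
For an integer $r$, the difference $\lceil r/2\rceil-\floor{r/2}$ is $1$ if
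$r$ is odd and $0$ if $r$ is even. In view of \eqref{eq:D} and
\eqref{eq:Phi}, statement (i) follows.

\step{Step 4. The remaining odd primes}
The entries $\binom{4x}iW(x+c)$ of the determinant $D_N$ satisfy
$|4(x+c)|\le2N$. By Lemma~\ref{lem:denom}, they lie in $\Z[\frac12]$ after
multiplication by $27\lcm(1,\dots,2N)^3$. This gives (ii). For any odd $p$
it also gives
$$
v_p(D_N)\log p\ge-2N\big(\log27+3\log(2N)\big),
$$
which is (iii) for odd $p$.

\step{Step 5. The prime $2$}
We split the rows of $M_N$ into two blocks of $N$ rows each, according to
the parity of $4x$.

Consider the block in which $4x$ is even, and apply \eqref{eq:Vand} with
$\alpha_x=W(x)$ and $\beta_x=W(x+1)$. If $|I|=k$, then $V(I)$ is divisible
by $2^{\binom k2}H(k)$, because a Vandermonde product of $k$ integers is
divisible by $H(k)$. Since $v_2(i!)\ge i-\log_2(i+1)$, we get
$$
v_2\big(V(I)V(J\setminus I)\big)\ge k^2+(N-k)^2-O(N\log N)
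\ge\tfrac12N^2-O(N\log N).
$$
By Lemma~\ref{lem:growth}(b), the numbers $\alpha_x$ and $\beta_x$ have
valuation at least $0$ if $x$ is a half-integer, and at least $-4|x|-4$ if
$x$ is an integer. The sum of $4|x|+4$ over the integers in $S_N$ is
$\frac14N^2+O(N)$. So every maximal minor of this block has valuation at
least
\begin{equation}\label{eq:even}
\tfrac14N^2-O(N\log N).
\end{equation}

Now consider the block in which $4x$ is odd. Write $4x=1+2w$, and expand
the powers of $4x$. Each maximal minor becomes an integer linear
combination of determinants with columns $2^iw^iW(x+c)$, for $N$ distinct
pairs $(i,c)$. By \eqref{eq:convex}, the factors $2^i$ contribute at least
$\floor{(N-1)^2/4}$ to the valuation. We take them out.

The rows form two strings $x_1,x_1+1,\dots,x_1+L-1$, each of length
$L=N/2+O(1)$. In each string, replace the rows by their successive
differences $\Delta^k$ at $x_1$, for $k=0,\dots,L-1$. This does not change
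the determinant. Along a string, $w^i$ is a polynomial in $2(x-x_1)$ with
integer coefficients, so $\Delta^j(w^i)$ is divisible by $2^jj!$. By
Lemma~\ref{lem:growth}(c),
$$
v_2\big(\Delta^{k-j}W\big)\ge2(k-j)-2\ge v_2\big(2^{k-j}(k-j)!\big)-2.
$$
The Leibniz rule
$\Delta^k(FG)(x)=\sum_j\binom kj\Delta^jF(x)\,\Delta^{k-j}G(x+j)$ now shows
that all entries of the row $\Delta^k$ have valuation at least
$v_2(2^kk!)-2=2k-O(\log N)$. Thus each string contributes
$\frac14N^2-O(N\log N)$. So every maximal minor of this block has
valuation at least
\begin{equation}\label{eq:odd}
\tfrac34N^2-O(N\log N).
\end{equation}

By \eqref{eq:even} and \eqref{eq:odd}, we have
$v_2(\det M_N)\ge N^2-O(N\log N)$. On the other hand,
$v_2\big(H(k_0)H(k_1)\big)\le\frac12(k_0^2+k_1^2)\le N^2+9$. This gives
(iii) for $p=2$, and the lemma is proved.
\end{proof}


\section{Orthogonal polynomials and Hankel determinants}\label{sec:Hankel}

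We need an upper bound for $|D_N|$ with the precise constant in front of
$N^2$. It comes from the classical connection between Hankel determinants
and three-term recurrences, which we use in the same way as
\cite[Sec.~5]{FK}.

\begin{thm}[{cf.\ \cite[Theorem~51.1]{Wall}}]\label{thm:Hankel}
Let $\mu_0,\mu_1,\dots$ be the moments of a positive measure supported on
at least $k$ points. Suppose that its monic orthogonal polynomials satisfy
$p_{j+1}(s)=(s+A_j)p_j(s)-B_jp_{j-1}(s)$. Then
$$
\det_{0\le i,j<k}(\mu_{i+j})=\prod_{j=0}^{k-1}\mu_0B_1B_2\cdots B_j.
$$
\end{thm}

The identity in the next lemma is known from the enumeration of domino
tilings of Aztec rectangles (cf.\ \cite{HG}). We include the short proof.

\begin{lem}\label{lem:Kraw}
For $0<k<2N$ we have
\begin{equation}\label{eq:Kraw}
\sum_{I\subseteq S_N,\ |I|=k}V(I)\,V(S_N\setminus I)
=2^{k(2N-k)}H(k)\,H(2N-k).
\end{equation}
\end{lem}

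\begin{proof}
Put $n=2N$, and label the points of $S_N$ by $s=4x+N\in\{0,\dots,n-1\}$.
Let $\omega(s)=1/\big(s!\,(n-1-s)!\big)$, which is the reciprocal of
$\prod_{s'\ne s}|s-s'|$. Since $V(S_N)=H(n)$, we have
\begin{equation}\label{eq:complement}
V(S_N\setminus I)=H(n)\,V(I)\prod_{s\in I}\omega(s).
\end{equation}
By the Cauchy--Binet formula, the left-hand side of \eqref{eq:Kraw} equals
$$
H(n)\det_{0\le i,j<k}\bigg(\sum_{s=0}^{n-1}\omega(s)\,s^{i+j}\bigg).
$$
The weight $\omega$ is that of the symmetric Krawtchouk polynomials. Here
$\mu_0=2^{n-1}/(n-1)!$ and $B_j=j(n-j)/4$ (see \cite[Sec.~1.10]{KS}). By
Theorem~\ref{thm:Hankel}, the Hankel determinant equals
$$
\prod_{j=0}^{k-1}\frac{2^{n-1-2j}\,j!}{(n-1-j)!}
=2^{k(n-k)}\frac{H(k)\,H(n-k)}{H(n)}.\qedhere
$$
\end{proof}

\begin{lem}\label{lem:size}
We have $\log|D_N|\le N^2\log2+O(N\log N)$.
\end{lem}

\begin{proof}
Laplace expansion along the first $k_0$ columns gives
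\begin{equation}\label{eq:Laplace}
\det M_N=\sum_{I\subseteq S_N,\ |I|=k_0}\pm V(I)\,V(S_N\setminus I)
\prod_{x\in I}W(x)\prod_{x\in S_N\setminus I}W(x+1).
\end{equation}
By Lemma~\ref{lem:growth}(a), each of the $2N$ values of $W$ in a term is
$O(N)$. So Lemma~\ref{lem:Kraw} yields
$|D_N|\le2^{k_0k_1}e^{O(N\log N)}$, and $k_0k_1\le N^2$.
\end{proof}

\begin{rem}
By \eqref{eq:complement} and \eqref{eq:Laplace}, $\det M_N$ is itself a
Hankel determinant with its denominators cleared. The corresponding weight
is $(-1)^s\omega(s)W(x)/W(x+1)$, where $s=4x+N$.
\end{rem}


\section{Auxiliary lemmas}\label{sec:aux}

The first lemma says that $\cL$ is irreducible. The argument is the one
behind Petkov\v sek's algorithm \cite{Petkovsek}.

\begin{lem}\label{lem:Riccati}
No rational function $\rho\in\Q(x)$ satisfies
\begin{equation}\label{eq:Riccati}
(x+1)^3\rho(x)\rho(x-1)-b(x)\rho(x-1)+x^3=0.
\end{equation}
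\end{lem}

\begin{proof}
Suppose that $\rho$ is a solution. Comparing leading terms, we see that
$\rho(\infty)$ is finite and is a root of $y^2-2y+1$. So $\rho=P/Q$ with
coprime monic polynomials of the same degree, and
$$
(x+1)^3P(x)P(x-1)-b(x)Q(x)P(x-1)+x^3Q(x)Q(x-1)=0.
$$
It follows that $P(x-1)$ divides $x^3Q(x)$, and that $Q(x)$ divides
$(x+1)^3P(x-1)$. Therefore $P(x-1)/Q(x)=x^i/(x+1)^i$ for some $i\ge0$. This
means that $\rho(x)=r(x+1)/r(x)$ with $r(x)=Q(x)/(x+1)^i$, and
\eqref{eq:Riccati} becomes $\cL r=0$.

The only possible pole of $r$ is at $-1$. If it occurred, the first term of
\eqref{eq:L1} would have a pole at $-2$, while the other two would not. So
$r$ is a monic polynomial, of degree $e$, say. But then, by \eqref{eq:L2},
the coefficient of $x^{e+1}$ in $\cL r$ is $e(e+2)+1\ne0$.
\end{proof}

\begin{lem}\label{lem:denom}
Let $Y$ be a positive integer. If $x\in\frac14\Z$ and $|4x|\le Y$, then
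$$
27\lcm(1,\dots,Y)^3\,W(x)\in\Z[\tfrac12].
$$
\end{lem}

\begin{proof}
For integers $x$ this follows from \eqref{eq:T}, and $W(x_0)=0$. By
\eqref{eq:sym}, it therefore suffices to prove the claim, without the
factor $27$, for $x=x_0+m$ with $m\ge1$.

Let $\theta=t\,\frac d{dt}$, and let $\cD$ be the differential operator
$$
\cD=\theta^3-t\,b(\theta)+t^2(\theta+1)^3.
$$
By $\cL W=0$, the formal series $y=\sum_{m\ge1}W(x_0+m)t^{x_0+m}$ satisfies
\begin{equation}\label{eq:inhom}
\cD y=(x_0+1)^3t^{x_0+1}.
\end{equation}

We factor $\cD$, using that it is the symmetric square of a hypergeometric
operator. Put $\delta=(1-t)\theta$ and $g=t(1-t)/4$. The series
$K=\sum_{k\ge0}\binom{2k}k^2(t/16)^k$ is a unit of $\Z[\frac12][[t]]$, and
it satisfies $\delta^2K=gK$. So $h=\delta K/K$ satisfies $\delta h=g-h^2$.
Applying $K^2\delta$ three times to $K^{-2}y$, we obtain successively
$$
\delta y-2hy,\quad
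K^2\big(\delta^2y-2h\,\delta y-2(g-h^2)y\big),\quad
K^4\big(\delta^3y-4g\,\delta y-2(\delta g)y\big).
$$
Furthermore $\delta^3-4g\delta-2(\delta g)=(1-t)\cD$, as one checks by
applying both sides to a power of $t$. Consequently,
$$
\cD=K^{-2}\circ\theta\circ(1-t)K^2\circ\theta\circ(1-t)K^2
\circ\theta\circ K^{-2}.
$$

Thus $y$ arises from the right-hand side of \eqref{eq:inhom} by
multiplications by units of $\Z[\frac12][[t]]$ and by three applications of
$\theta^{-1}$. The operator $\theta^{-1}$ divides the coefficient of $t^x$
by $x$, and here $4x$ is a positive integer. On the coefficients with
$4x\le Y$, each application therefore costs at most one factor
$\lcm(1,\dots,Y)$.
\end{proof}

\begin{lem}\label{lem:growth}
Let $x\in\frac14\Z$.
\begin{enumerate}
\item[(a)] We have $W(x)=O(|x|+1)$.
\item[(b)] If $x\in\Z$, then $v_2(W(x))\ge-4|x|$. If $x\in\frac12+\Z$, then
$v_2(W(x))\ge0$.
\item[(c)] If $4x$ is odd, then $v_2(\Delta^kW(x))\ge2k-2$ for all $k\ge0$.
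\end{enumerate}
\end{lem}

\begin{proof}
Put $Z(x)=(x+1)\Delta W(x)$. By \eqref{eq:L2}, for $x\ne-1,-2$,
\begin{equation}\label{eq:system}
\begin{split}
W(x+1)&=W(x)+\frac{Z(x)}{x+1},\\
Z(x+1)&=\frac{(x+1)^2}{(x+2)^2}Z(x)-\frac{x+\frac32}{(x+2)^2}W(x+1).
\end{split}
\end{equation}

(a) For $x\ge0$, these equations show that $\max(|W|,|Z|)$ grows by a factor
of at most $(x+2)/(x+1)$ from $x$ to $x+1$. For negative $x$ use
\eqref{eq:sym}.

(b) The first claim follows from \eqref{eq:T}. For the second, write the
recurrence as
$$
(2x+2)^3W(x+1)+(2x)^3W(x-1)=2(2x+1)\big((2x+1)^2+1\big)W(x).
$$
For $x\in\frac12+\Z$ all three coefficients are integers, and the two on
the left are odd.

(c) With $u=4x$, the system \eqref{eq:system} reads
$$
\Delta W(x)=\frac4{u+4}Z(x),\qquad
\Delta Z(x)=-\frac{4(u+6)}{(u+8)^2}\big(2Z(x)+W(x+1)\big).
$$
Let $R$ be the ring generated by $\Z[u]$ and all $1/(u+4j)$, $j\in\Z$. Its
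elements take values in $\Z_{(2)}$ at odd integers. Moreover
$F(u+4)-F(u)\in4R$ for every $F\in R$, since this holds for the generators.

The column vector $\mathbf w=(W,Z)^{\mathsf T}$ satisfies
$\mathbf w(x+1)=(1+4B(u))\,\mathbf w(x)$, where $B$ is a matrix over $R$.
At odd integers $u$, the matrix $1+4B(u)$ is invertible over $\Z_{(2)}$.
Since $4\mathbf w(x_0)\in\Z^2$, we have $4\mathbf w(x)\in\Z_{(2)}^2$ on the
whole coset. For any matrix $G$ over $R$,
$$
\Delta(G\mathbf w)=\big(G(u+4)-G(u)+4G(u+4)B(u)\big)\mathbf w.
$$
By induction, $\Delta^k\mathbf w=4^kG_k\mathbf w$ with a matrix $G_k$ over
$R$. This proves (c).
\end{proof}

\begin{lem}\label{lem:primes}
As $N\to\infty$,
$$
\sum_{\sqrt{2N}<p\le2N}\Phi_N(p)\log p=\Big(2\log2-\frac23+o(1)\Big)N^2.
$$
\end{lem}

\begin{proof}
We have $\Phi_N(p)=O(N)$, and $\Phi_N(p)=0$ for $p>2N$. So we may sum over
all primes, at the cost of an error $O(N^{3/2})$. Let
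$\vartheta(X)=\sum_{p\le X}\log p\sim X$. As $j\to\infty$,
$$
\sum_{p:\ \floor{j/p}\text{ odd}}\log p
=\sum_{m\ge1}(-1)^{m-1}\vartheta(j/m)\sim j\log2.
$$
Here the limit may be taken term by term, because the series alternates and
its terms decrease. Summing over $j<2N$, we see that the first term of
\eqref{eq:Phi} contributes $(2\log2+o(1))N^2$. Next,
$$
\sum_p(X-p)_+\log p=\int_0^X\vartheta(y)\,dy\sim\frac{X^2}2.
$$
So the second term of \eqref{eq:Phi} contributes $(\frac14+o(1))N^2$, and
the third contributes $-\big(\frac12+\frac14+\frac16+o(1)\big)N^2$. Finally,
$\frac14-\frac{11}{12}=-\frac23$.
\end{proof}


\section{Concluding comments and open problems}\label{sec:open}

(1) The proof succeeds because $\log2>\frac23$. We have not tried to
optimize the constant in \eqref{eq:main}. The four cosets in $S_N$ could be
given different lengths, and Step~5 makes no use of $2$-adic regularity on
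$\frac12+\Z$. However, we see no way of reaching the expected density $1$
along these lines. Our method also says nothing about the existence of
infinitely many {\em non\/}-ordinary primes.

\smallskip
(2) Theorem~\ref{thm:main} covers only $f$ and its twists. By
\cite[Theorem~1]{LTYZ}, the values of $U_{(p-1)/2}$ at $-\frac13$ and
$-\frac16$ are congruent modulo $p$ to coefficients of newforms of weight
$4$ and levels $36$ and $72$. Our estimates are not strong enough to treat
these forms. What helps in the case of $f$ is that the two congruences of
Theorem~\ref{thm:super} involve the same form up to twist. Can the argument
be extended to all fourteen hypergeometric forms in \cite{LTYZ}, perhaps by
shifting several parameters of the Wilson polynomials at once?

\smallskip
(3) The exponent $3$ in \eqref{eq:LU} equals the weight of $f$ minus one.
It causes the denominators at the outer points, but it is also responsible
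for the term $(2N-8p)_+$ in \eqref{eq:Phi}. Is there a recurrence with a
comparable balance for some non-CM newform of weight greater than $4$? The
case of Ramanujan's function $\tau(n)$ would be of particular interest.


\end{document}
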